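\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}

\title{Prize-Collecting Steiner Tree: A 1.37 Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Prize-Collecting Steiner Tree (PCST) problem, edges have costs and vertices have penalties. The goal is a tree that minimizes its own cost plus the penalties of the vertices it misses. Steiner Tree is the special case in which every penalty is zero or prohibitively large.

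The best known approximation factor for PCST is $1.7994$, due to Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi (STOC'24). The natural target has been $\ln(4)+\eps\approx1.3863$, which Byrka, Grandoni, Rothvo{\ss}, and Sanit\`a (STOC'10) obtained for Steiner Tree and which has remained the best factor for that special case.

We give a deterministic polynomial-time $(1+1/\ee+\eps)$-approximation for PCST, where $1+1/\ee<1.368$. This improves both results. For Steiner Tree, a randomized variant achieves $1.347$.
\end{abstract}

\section{Introduction}

The Steiner Tree problem asks for a cheapest tree connecting given terminals in a weighted graph. It is NP-hard to approximate within $96/95$~\cite{CC}, and a minimum spanning tree on the terminals is a $2$-approximation. Zelikovsky~\cite{Z} obtained the factor $11/6$, Karpinski and Zelikovsky~\cite{KZ} obtained $1.65$, and Robins and Zelikovsky~\cite{RZ} obtained $1.55$. In 2010, Byrka, Grandoni, Rothvo{\ss}, and Sanit\`a~\cite{BGRS} reached $\ln(4)+\eps$ by iterative randomized rounding. The same factor was later obtained through matroids~\cite{GORZ} and through local search~\cite{TZ}. To our knowledge it has not been improved; see~\cite{PT} for a recent account.

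In the Prize-Collecting Steiner Tree (PCST) problem, any vertex $v$ may be left out at the price of a penalty $\pi(v)$. We look for a tree $T$ minimizing
\[
\sum_{e\in E(T)}c(e)+\sum_{v\notin V(T)}\pi(v).
\]
Bienstock, Goemans, Simchi-Levi, and Williamson~\cite{BGSW} gave a $3$-approximation, and Goemans and Williamson~\cite{GW} gave a $2$-approximation. Archer, Bateni, Hajiaghayi, and Karloff~\cite{ABHK} obtained $1.9672$. The best previous factor, and the closest work to this one, is the $1.7994$ of Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi~\cite{AGHJM}. The last two algorithms use the Goemans--Williamson algorithm to select terminals and then call a Steiner Tree algorithm, so they lose in both steps.

A similar gap exists for the prize-collecting traveling salesperson problem. Its factor was lowered to $1.599$ by Blauth, Klein, and N\"agele~\cite{BKN} and then to $1.556$ by Li~\cite{Li}, which is still above the factor known without penalties. For PCST we prove the factor $1+1/\ee+\eps$ (Theorem~\ref{thm:main}), which is below the previous factor for Steiner Tree itself.

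\subsection{Contribution Overview}

We solve the rooted problem, where the tree must contain a given vertex $r$. Trying every root solves the unrooted problem. Throughout, $\alpha=1+1/\ee$. The algorithm has three parts.

\paragraph{Forests with an opening cost.}
We first allow a forest in which each component other than that of $r$ pays an opening cost $\mu$. When $\mu$ is small, an optimal forest can be cut at little cost into trees with constantly many terminals each. The problem then has a set-cover LP of polynomial size. In this LP every chosen tree is attached directly to the root, so each vertex it covers can serve as a root for later trees.

\paragraph{Rounding with prescribed marginals.}
As in~\cite{BGRS,CKP}, we repeatedly sample trees from the LP. We buy only a part of each sampled tree, chosen so that every vertex is eventually covered with its LP probability. The penalties therefore cost essentially what they cost in the LP. For each tree $T$ we find a number $\Lambda\le c(T)$ such that, when a fraction $s$ of the covering remains to be done, the part we buy has expected cost at most
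\[
\min\{\,c(T)-\Lambda+s\Lambda,\ \ s\,(c(T)+\Lambda)\,\}.
\]
This holds however the covered vertices are correlated. Integrating against $ds/s$ gives at most $\alpha\,c(T)$. The first bound is related to the loss of a component~\cite{KZ,RZ}. The second comes from a variant of the moat growing of~\cite{GW}, which we describe in the coloring language of~\cite{AGHJM}. Prescribing marginals is familiar from online rounding~\cite{Al}. We derandomize by storing a distribution of small support, following Buchbinder and Feldman~\cite{BF}.

\paragraph{Iterative algorithm.}
Having computed a forest, we contract its components and repeat with a larger $\mu$. Vertices outside the forest pay their penalties for now, but a later path may pick them up. We record this possibility by shortening distances. The loss in an iteration is governed by $\mu$ times the number of components, and trying several values of $\mu$ makes the total loss negligible.

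\paragraph{Outline.}
Section~\ref{sec:round} presents the rounding. Section~\ref{sec:iter} presents the iterative algorithm and proves the main theorem. Section~\ref{sec:need} discusses the role of each part and gives the better factor for Steiner Tree.

\subsection{Preliminaries}

After taking shortest-path distances, an instance is $I=(V,d,r,\pi)$, where $d$ is a metric in which zero distances are allowed, $\pi\ge0$, and $\pi(r)=0$. All data are rational. A \emph{terminal} is a vertex with positive penalty, and $n(I)$ is the number of terminals. Functions on vertices or edges extend to sets and subgraphs by summation. We write $\st(A)$ for the minimum length of a tree containing $A$. For $|A|$ bounded by a constant, such a tree can be found in polynomial time~\cite{DW}.

A \emph{forest for $I$} is a forest $X$ in the complete graph on $V$ with $r\in V(X)$. Isolated vertices are allowed. Its components not containing $r$ are \emph{clusters}, and $m(X)$ is their number. Vertices outside $V(X)$ are \emph{leftover}. Define
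\[
\cost_I(X)=d(X)+\pi(V\setminus V(X)),\qquad \val_\mu(X)=\cost_I(X)+\mu\,m(X).
\]
Let $\OPT_\mu(I)$ be the minimum of $\val_\mu$. The PCST optimum $\OPT(I)$ is the minimum of $\cost_I(X)$ subject to $m(X)=0$. Whenever a construction creates cycles, we pass to a spanning forest at its end.

\section{The Rounding Algorithm}\label{sec:round}

In this section we work in a connected graph with root $r$ and nonnegative edge costs $c$. For vertex sets $Z\ni r$ and $B$, let $f_Z(B)$ be the minimum cost of an edge set connecting each vertex of $B$ to some vertex of $Z$.

Let $T$ be a tree rooted at $r$. For an edge $e$ of $T$, let $V_e$ be the set of vertices below $e$, and let $h(e)$ be the maximum cost of a downward path whose first edge is $e$. An \emph{antichain} is a set of edges none of which is below another. Define
\[
\Lambda(T)=\max\Big\{\sum_{e\in E'}h(e): E'\text{ is an antichain of }T\Big\}.
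\]
The paths belonging to an antichain are edge-disjoint, so $\Lambda(T)\le c(T)$.

\begin{definition}[Pricing]
Let $p:V(T)\setminus\{r\}\to\mathbb R_{\ge0}$. A \emph{$(K,M)$-pricing} of $(T,p)$ is a vector $a$ with $0\le a\le p$ and $\sum_va_v\le M$ that has the following property. For every partition $V(T)=Z\cup U$ with $r\in Z$, some $B\subseteq U$ satisfies
\[
f_Z(B)+p(U\setminus B)\le K+a(U).
\]
\end{definition}

One vector $a$ must work for all $Z$. We construct two pricings. They are used only in the analysis.

\begin{lemma}\label{lem:first}
Every $(T,p)$ has a $(c(T)-\Lambda(T),\,\Lambda(T))$-pricing.
\end{lemma}

\begin{proof}
Take an antichain and downward paths attaining $\Lambda(T)$. Buy all edges outside these paths, at cost $c(T)-\Lambda(T)$, and call the resulting components of $V(T)$ \emph{groups}. The group of $r$ contains the top vertex of every path. Each other group contains exactly one path vertex. We treat each path separately.

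Let $G_1,\dots,G_q$ be its non-root groups from bottom to top, and let $e_j$ be the path edge just above $G_j$. Start with $a=0$. For $j=1,\dots,q$, charge $c(e_j)$ to the vertices of $G_j$, then $G_{j-1}$, and so on, raising each $a_v$ up to at most $p_v$. If all these vertices reach their limits, the rest of $c(e_j)$ stays uncharged. Over all paths, $\sum_va_v\le\Lambda(T)$.

Call a group \emph{full} if $a=p$ on it at the end. A \emph{block} consists of a non-full group, the maximal run of full groups directly above it, and the edges $e_j$ of all these groups. No charge passes below a non-full group. Hence each edge $e_j$ of a block is charged entirely to groups $G_i$ of that block with $i\le j$.

Given $Z$, walk up each block from its lowest group, buying edges until reaching a group that meets $Z$ or leaving the block. By induction from the top, all non-full groups are now connected to $Z$. Let $B$ be the set of vertices of $U$ connected to $Z$. The bought path edges were charged to vertices of $B$, so they cost at most $a(B)$. Vertices of $U\setminus B$ lie in full groups, so $p(U\setminus B)=a(U\setminus B)$.
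\end{proof}

\begin{lemma}\label{lem:second}
Every $(T,p)$ has a $(0,\,c(T)+\Lambda(T))$-pricing.
\end{lemma}

\begin{proof}
We may assume that all edges of $T$ have positive cost. The general case follows by a limit, since $a$ ranges over a compact set. View each edge $e$ as a segment of length $c(e)$, and write $|F|$ for the length of a point set $F\subseteq T$.

\emph{Reserves.} Start with $\beta=0$ and process the edges bottom-up. At edge $e$, raise $\beta$ on $V_e$, subject to $\beta\le p$, until $\beta(V_e)\ge h(e)$ or $\beta=p$ on $V_e$. By induction, just after this step $\beta(V_e)$ is at most the largest $h$-weight of an antichain among $e$ and the edges below it. So in the end $\sum_v\beta_v\le\Lambda(T)$, and
\begin{equation}\label{eq:reserve}
\beta(V_e)\ge h(e)\quad\text{whenever some $w\in V_e$ has $\beta_w<p_w$.}
\end{equation}

\emph{Coloring.} Give each $v\ne r$ the budget $p_v-\beta_v$, and give $r$ an infinite budget. Initially each vertex is a component. A component is \emph{active} while one of its vertices has unspent budget. We call it \emph{dead} if at some moment of its existence it has none. An active component colors every edge leaving it at unit speed, from its own end, and pays for \emph{all} the length it colors out of the budgets of its vertices. When an edge is fully colored, its two components merge. Simultaneous merges are handled one at a time. The process ends with a single component.

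Let $b_v$ be the amount spent by $v\neq r$, and set $a=\beta+b$. Then $0\le a\le p$ and $\sum_va_v\le c(T)+\Lambda(T)$.

The sets that are components at some time form a laminar family. For such a set $S$, let $\col(S)$ be the closed point set consisting of $S$ and everything colored by $S$ or its subsets. It is connected, and for disjoint components these sets overlap in length zero. If $r\notin S$, then $b(S)\ge|\col(S)|$. If $S$ is dead, equality holds and $a=p$ on $S$.

Now fix $Z$ and $U$. Call a component \emph{free} if it is contained in $U$. Let $\mathcal D$ consist of the maximal sets among the free dead components. A vertex in no member of $\mathcal D$ is \emph{live}; in particular, all of $Z$ is live. Points of $\bigcup_{D\in\mathcal D}\col(D)$ are \emph{prepaid}, and $\ell(F)$ denotes the length of the part of $F$ that is not prepaid.

Let $\mathcal S$ consist of those maximal free components that are not dead. Each live vertex of $U$ lies in one member of $\mathcal S$. Each $S\in\mathcal S$ contains a live vertex, namely any vertex that still has budget when $S$ merges. By maximality, $S$ merges with a component $S^+$ that meets $Z$. Let $t_S$ be the time of this merge and $x_S$ the point where the two colored regions meet.

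\emph{Claim A. If a component $C$ at time $t$ contains a live vertex, then every point of the current $\col(C)$ is joined to a live vertex of $C$ by a path $P$ with $\ell(P)\le t$.}

This holds initially. It is preserved by growth and by merging two components that both contain live vertices. Suppose that $C_1$ has a live vertex and merges with $C_2$, which has none. No member of $\mathcal D$ contains $C_1\cup C_2$, so $C_2$ is a union of members of $\mathcal D$. Thus $C_2$ is free and has no budget left. Hence $\col(C_2)$ is prepaid, and it touches $\col(C_1)$. This proves Claim A.

\emph{Claim B. For each $S\in\mathcal S$, there is a connected set $R_S\subseteq\col(S)$ that contains $x_S$ and all live vertices of $S$, and satisfies}
\[
\ell(R_S)+t_S\le\ell(\col(S))+\beta(S\cap R_S).
\]

Let $w\in S$ be live and let $e'$ be any edge leaving $S$. The component of $w$ is active from the start until $S$ merges. In particular $\beta_w<p_w$. During this time the component colors the path from $w$ to the outer end of $e'$ at unit speed, and the length it colors is not prepaid. So
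\begin{equation}\label{eq:growth}
\text{this path contains a part of $\col(S)$ of $\ell$-length at least $t_S$.}
\end{equation}
Let $e$ be the edge on which $S$ merges. If $e$ is the only edge leaving $S$, then $S=V_e$ because $r\notin S$. By \eqref{eq:reserve} and \eqref{eq:growth}, $\beta(S)\ge h(e)\ge t_S$, so $R_S=\col(S)$ works.

Otherwise, let $Q$ be the smallest subtree of $T$ containing all edges that leave $S$. Its leaves are the outer ends of these edges. For $w\in S$, let $u(w)\in S$ be the vertex of $Q$ nearest to $w$. Choose a live $w\in S$ for which $u=u(w)$ is farthest from $e$. As $u$ is not a leaf of $Q$, it lies between $e$ and some other edge $e'$ leaving $S$. Let $\Gamma$ be the connected part of $T\setminus\{u\}$ containing the interior of $e'$, and put $R_S=\col(S)\setminus\Gamma$. This set is connected and contains $x_S$. By the choice of $w$, it contains every live vertex of $S$.

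Let $\lambda$ be the distance from $u$ to $w$ in $T$. By \eqref{eq:growth}, $\ell(R_S)\le\ell(\col(S))-(t_S-\lambda)$. It remains to show $\beta(S\cap R_S)\ge\lambda$, which is trivial if $w=u$. Otherwise let $g$ be the first edge on the path from $u$ to $w$. Neither $g$ nor any edge beyond it leaves $S$. So the vertices beyond $g$ lie in $S\cap R_S$. They do not include $r$, and therefore they form $V_g$. Now \eqref{eq:reserve} gives $\beta(V_g)\ge h(g)\ge\lambda$. This proves Claim B.

\emph{The solution.} Let $F$ consist of the prepaid points and, for each $S\in\mathcal S$, the set $R_S$ and the path of Claim A from $x_S$ to a live vertex of $S^+$. That vertex is in $Z$ or in a member of $\mathcal S$ that merged earlier. By induction on the order of merges, $F$ connects every $R_S$, and hence every live vertex, to $Z$.

Let $B$ be the set of vertices of $U$ that $F$ connects to $Z$. The sets $S\cap R_S$ are disjoint subsets of $B$. Also, $\ell(\col(S))$ is at most the amount spent by the live vertices of $S$, because $b(S)\ge|\col(S)|$ and $b(D)=|\col(D)|$ for $D\in\mathcal D$. Therefore
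\[
|F|\le\sum_{D\in\mathcal D}b(D)+\sum_{S\in\mathcal S}\big(\ell(R_S)+t_S\big)\le b(U)+\beta(B).
\]
The set $U\setminus B$ is a union of members $D$ of $\mathcal D$. Removing their sets $\col(D)$ from $F$ saves $b(U\setminus B)$ and keeps $B$ connected to $Z$. Partly included edges can be removed as well. Hence $f_Z(B)\le b(B)+\beta(B)=a(B)$, while $p(U\setminus B)=a(U\setminus B)$.
\end{proof}

By duality, the pricings give a statement about random sets. Define
\[
g_T(s)=\min\{\,c(T)-\Lambda(T)+s\Lambda(T),\ \ s\,(c(T)+\Lambda(T))\,\}.
\]

\begin{lemma}\label{lem:serve}
Let $A\subseteq V(T)\setminus\{r\}$ and $s\in[0,1]$. Let $Z\ni r$ be a random vertex set with $\Pr[v\notin Z]\ge s$ for all $v\in A$. There is a random set $B\subseteq A\setminus Z$, jointly distributed with $Z$, such that $\Pr[v\in B]=s$ for all $v\in A$ and $\Ex[f_Z(B)]\le g_T(s)$.
\end{lemma}

\begin{proof}
Minimize $\Ex[f_Z(B)]$ over the conditional distributions of $B\subseteq A\setminus Z$ given $Z$, subject to $\Pr[v\in B]\ge s$ for $v\in A$. This linear program is feasible, as $B=A\setminus Z$ shows. By LP duality, there are multipliers $p\in\mathbb R^A_{\ge0}$ for which its optimum equals
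\[
s\,p(A)+\Ex\Big[\min_{B\subseteq A\setminus Z}\big(f_Z(B)-p(B)\big)\Big].
\]
Extend $p$ by zero and take a $(K,M)$-pricing $a$ of $(T,p)$. Apply it to $Z\cap V(T)$ and intersect the resulting set $B$ with $A$. This bounds the inner minimum by $K-\sum_{v\in A\setminus Z}(p_v-a_v)$. Since $a\le p$, the optimum is at most
\[
s\,p(A)+K-s\sum_{v\in A}(p_v-a_v)\le K+sM.
\]
Lemmas~\ref{lem:first} and~\ref{lem:second} now bound it by $g_T(s)$. Finally, delete vertices from $B$ at random to make each probability exactly $s$. This does not increase $f_Z(B)$.
\end{proof}

\begin{lemma}\label{lem:integral}
The function $g_T(s)/s$ is nonincreasing, and $\int_0^1 g_T(s)\,\frac{ds}{s}\le\alpha\,c(T)$.
\end{lemma}

\begin{proof}
Write $c=c(T)$, $\Lambda=\Lambda(T)$, and $K=c-\Lambda$. Then $g_T(s)/s=\Lambda+\min\{K/s,\,c\}$. If $K=0$, the integral is $c$. Otherwise it is $\Lambda+K+K\ln(c/K)\le c+c/\ee$.
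\end{proof}

Fix a positive integer $k$, and let $N$ be the set of terminals. For each nonempty $A\subseteq N$ with $|A|\le2k$, let $T_A$ be a cheapest tree containing $A\cup\{r\}$. Consider
\begin{equation}\label{eq:lp}
\LP=\min\Big\{\sum_Ac(T_A)\,x_A+\sum_{v\in N}\pi(v)(1-y_v)\ :\ y_v=\sum_{A\ni v}x_A\le1\ \ (v\in N),\ \ x\ge0\Big\}.
\end{equation}

\begin{lemma}\label{lem:round}
For fixed $k$ and $\eps>0$, a tree $F\ni r$ with $c(F)+\pi(N\setminus V(F))\le(\alpha+\eps)\LP$ can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}
Let $x$ be optimal. If $\LP=0$, take the union of the trees in its support. Otherwise put $\delta=1/(|N|+1)$ and $s_j=(1-\delta)^j$. Note that $\delta\sum_Ax_A\le1$.

A \emph{state} is a pair $(F,Z)$, where $F$ is a connected subgraph and $r\in Z\subseteq V(F)$. We keep an explicit distribution on states, initially concentrated on $(\{r\},\{r\})$. After $j$ rounds it will satisfy
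\begin{equation}\label{eq:marginal}
\Pr[v\in Z]=y_v(1-s_j)\qquad(v\in N).
\end{equation}
The next round chooses a possibly empty set $B\subseteq N\setminus Z$ of size at most $2k$. It connects $B$ to $Z$ at cost $f_Z(B)$ and replaces $Z$ by $Z\cup B$. We choose the joint distribution of the state and $B$ by a linear program. The program minimizes $\Ex[f_Z(B)]$, subject to the current probability of each state and to $\Pr[v\in B]=\delta y_vs_j$ for $v\in N$. These constraints preserve \eqref{eq:marginal}.

The program has a solution of value at most $\delta\sum_Ax_A\,g_{T_A}(s_j)$. To see this, pick each $A$ with probability $\delta x_A$, independently of the state, and choose $B$ by Lemma~\ref{lem:serve}. With the remaining probability take $B=\emptyset$. The lemma applies because \eqref{eq:marginal} gives $\Pr[v\notin Z]\ge s_j$.

By Lemma~\ref{lem:integral},
\[
\sum_{j\ge0}\delta\,g_{T_A}(s_j)=\sum_{j\ge0}(s_j-s_{j+1})\frac{g_{T_A}(s_j)}{s_j}\le\alpha\,c(T_A).
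\]
So $\Ex[c(F)]\le\alpha\sum_Ac(T_A)x_A$ at all times. Stop when $s_j\,\pi(N)\le\eps\LP$. By \eqref{eq:marginal}, the expected penalty is then at most $\sum_v\pi(v)(1-y_v)+\eps\LP$. The best state in the support has the required cost.

The number of rounds is polynomial in the input length. Each round has one equation per state and one per terminal, so a basic optimal solution enlarges the support by at most $|N|$. The constraint matrix has entries in $\{0,1\}$. Thus each round multiplies the common denominator of the probabilities by an integer of polynomial length, and all numbers keep polynomial length.
\end{proof}

\begin{corollary}\label{cor:forest}
For fixed $k$ and $\eps>0$, there is a deterministic polynomial-time procedure $\textsc{Round}(I,\mu)$ that returns a forest $X$ for $I$ with
\[
\val_\mu(X)\le(\alpha+\eps)\big(\OPT_\mu(I)+\mu\,n(I)/k\big).
\]
\end{corollary}

\begin{proof}
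Apply Lemma~\ref{lem:round} to the complete graph with $c(rv)=\min\{d(r,v),\mu\}$ and $c=d$ on the other edges. From the resulting tree delete the edges $rv$ with $d(r,v)>\mu$. This gives a forest of value at most $(\alpha+\eps)\LP$.

To bound $\LP$, take an optimal forest and root each component, using $r$ for its own component. While a component has at least $k$ unassigned terminals, take a lowest vertex $u$ whose subtree has that many. Collect $u$ and then its child subtrees, one at a time, until at least $k$ unassigned terminals are collected. There are at most $2k$ of them, and we assign them to a new set $A$. Remove the collected child subtrees and their edges to $u$. Then $c(T_A)$ is at most the removed length plus $\mu$. This step occurs at most $n(I)/k$ times.

The unassigned terminals left in a component, if any, form one last set. Its cost is at most the remaining length, plus $\mu$ if the component is a cluster. All these sets form a solution of \eqref{eq:lp} of value at most $\OPT_\mu(I)+\mu\,n(I)/k$.
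\end{proof}

\section{The Iterative Algorithm}\label{sec:iter}

Fix $\eps\le10^{-3}$ with $1/\eps$ an integer, and set $J=1/\eps^2$ and $k=J\,4^J$. We first define the instance that remains after a forest has been chosen.

\begin{definition}[Saturated forest]
A forest $X$ is \emph{$\mu$-saturated} if $\pi(A)\le\st(A)+\mu$ for every set $A$ of at most $2k$ leftover terminals.
\end{definition}

The procedure $\textsc{Saturate}(X,\mu)$ adds a shortest tree on a violating set $A$ as long as one exists. Each addition covers a new terminal and lowers $\val_\mu$. Afterwards, if $\mu\ge\max_vd(r,v)$, it joins every cluster to $r$ by an edge. This does not raise $\val_\mu$ or change the leftover vertices.

\begin{definition}[Links and the residual instance]\label{def:res}
Let $X$ be a $\mu$-saturated forest for $I$, and put $L=\mu/\eps$. For a tree $P$ containing distinct vertices $u,v$, the \emph{bundles} of $P$ are the components left after deleting the edges of its $u$--$v$ path. A \emph{$u$--$v$ link} is a pair $(P,A)$ in which every bundle of $P$ has length at most $L$, and $A\subseteq V(P)$ is a set of at most $2k$ leftover terminals. Its weight is
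\[
d(P)-\pi(A)+L+\mu,
\]
which is positive by saturation. Let $w(u,v)=0$ if $u$ and $v$ are in the same component of $X$. Otherwise let $w(u,v)$ be the minimum of $d(u,v)$ and the weights of all $u$--$v$ links.

The \emph{residual instance} is $I'=(V,d',r,\pi')$, where $d'$ is the shortest-path metric of $w$. One representative vertex of each cluster $C$ gets the penalty $\pi'(C)=\max\{0,\pi(C)-d(C)\}$. All other penalties are zero.
\end{definition}

We have $d'\le d$ and $n(I')\le m(X)$. In a link, we may delete leaves and shortcut vertices of degree two that are outside $A\cup\{u,v\}$, without lengthening $P$ or any bundle. So links with at most $4k+2$ vertices suffice, and $I'$ can be computed by enumeration.

Algorithm~\ref{alg:main} assumes $\OPT(I)>0$. Otherwise all terminals are at distance zero from $r$, and the problem is trivial.

\begin{algorithm}[ht]
\caption{Iterative PCST algorithm}\label{alg:main}
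\textbf{Input:} an instance $I=(V,d,r,\pi)$. \quad \textbf{Output:} a tree containing $r$.
\begin{algorithmic}[1]
\State $I_1\gets I$ and $\mu_0\gets\Delta/|V|$, where $\Delta$ is the least positive distance or penalty
\For{$i=1,2,\dots$}
  \For{$j=2J,\,2J-1,\dots,J+1$}
    \State $\nu_j\gets2^j\mu_{i-1}$ and $X^j\gets\textsc{Round}(I_i,\nu_j)$
    \If{$j<2J$ and $\val_{\nu_j}(X^{j+1})<\val_{\nu_j}(X^j)$} $X^j\gets X^{j+1}$ \EndIf
    \State $X^j\gets\textsc{Saturate}(X^j,\nu_j)$
  \EndFor
  \State $(\mu_i,X_i)\gets(\nu_j,X^j)$ for a $j$ minimizing $\nu_j\,m(X^j)$
  \State $I_{i+1}\gets$ the residual instance for $I_i$, $X_i$, and $\mu_i$
  \If{$m(X_i)=0$}
    \State \Return the tree obtained by lifting $X_i$ to $I_{i-1},\dots,I_1$ with Lemma~\ref{lem:lift}
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

The first two lemmas concern one iteration and use the notation of Definition~\ref{def:res}. We begin by showing that the shortened distances can be realized, even when several links use the same leftover terminals.

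\begin{lemma}\label{lem:lift}
Given a forest $X'$ for $I'$, we can find in polynomial time a forest $Y$ for $I$ with $m(Y)\le m(X')$ and
\[
\cost_I(Y)\le\cost_I(X)+\cost_{I'}(X').
\]
\end{lemma}

\begin{proof}
Replace each edge of $X'$ by a shortest $w$-path and take a spanning forest $\widetilde X$. Then $w(\widetilde X)\le d'(X')$, $V(\widetilde X)\supseteq V(X')$, and $m(\widetilde X)\le m(X')$.

Start $Y$ with $r$ and one vertex of each cluster of $\widetilde X$. Initially and after each step, add to $Y$ every component of $X$ that it meets. Process the edges $uv$ of $\widetilde X$ outward from the starting vertices, so that $u$ is already in $Y$. If $v$ is in $Y$ too, do nothing. This covers the case where $u$ and $v$ share a component of $X$. Otherwise, if $w(u,v)=d(u,v)$, add the edge $uv$.

In the remaining case, $w(u,v)$ is the weight of a link $(P,A)$. Order its bundles from $u$ to $v$, and let $G$ be the last one that meets $Y$. Let $P_0$ be the subtree of $P$ up to and including $G$, and let $A_0=A\cap V(P_0)$. Add $G$ and the part of $P$ after $G$ to $Y$. All of $A\setminus A_0$ is newly covered, and saturation gives $\pi(A_0)\le d(P_0)+\mu$. So the added length minus the newly covered leftover penalty is at most
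\[
d(P)-d(P_0)+L-\pi(A)+\pi(A_0)\le w(u,v).
\]

No step increases the number of components of $Y$, and in the end $V(Y)\supseteq V(X')$. The processed edges and the leftover vertices together contribute at most $w(\widetilde X)+\pi(V\setminus V(X))$ to $\cost_I(Y)$. A component $C$ of $X$ that was added contributes at most $d(C)$. Any other component $C$ contributes $\pi(C)\le d(C)+\pi'(C)$, and $X'$ pays $\pi'(C)$ because it misses $C$. Summing proves the lemma.
\end{proof}

Next we show that the optimum drops by nearly the optimum of the forest problem. This holds for every saturated forest, however it was obtained.

\begin{lemma}\label{lem:progress}
With $m=m(X)$ and $n=n(I)$,
\[
\frac{\OPT_\mu(I)}{1+\eps}+\OPT(I')\le\OPT(I)+7L\Big(m+\frac nk\Big).
\]
\end{lemma}

\begin{proof}
Let $T$ be an optimal tree for $I$. We divide its edges between the two problems on the left.

\emph{Connecting paths.} Let $Y$ initially be the vertex set of the root component of $X$. While $T$ contains a vertex of $V(X)\setminus Y$, choose a shortest path $Q$ in $T$ from $Y$ to $V(X)\setminus Y$, with the fewest edges in case of ties. Add to $Y$ the vertices of $Q$ and of the cluster reached. The inner vertices of $Q$ were outside $Y\cup V(X)$, so this produces at most $m$ edge-disjoint paths. Together with $X$, they connect to $r$ every cluster that meets $T$.

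From each $Q$, remove the edges of its maximal prefix and its maximal suffix of length at most $L$. If edges remain, they form the \emph{core} of $Q$. An inner vertex $x$ of a core is at distance more than $L$ in $T$ from both ends of $Q$. It follows that
\begin{equation}\label{eq:far}
\text{$x$ is at distance more than $L$ in $T$ from every vertex of $V(X)\cap V(T)$.}
\end{equation}
Indeed, a vertex within distance $L$ was in $Y$ or in $V(X)\setminus Y$ when $Q$ was chosen, and either case would give a shorter path.

\emph{Pieces.} Delete the edges of all cores from $T$ and call the components \emph{pieces}. A piece is \emph{special} if it contains $r$, an end of a core, or vertices of two cores. The incidence graph of pieces and cores is a forest, because a cycle in it would give a closed trail in $T$. So at most $m$ pieces meet two cores, and at most $3m$ special pieces avoid $r$.

Every other piece contains exactly one core vertex, which is an inner vertex. Call such a piece a \emph{twig} if it has length at most $L$ and at most $k$ terminals. Let $W$ be the set of all vertices of twigs. By \eqref{eq:far}, they are all leftover. Let $T_1$ be the union of the pieces that are not twigs, and let $T_2$ be the union of the cores and twigs. Then $d(T)=d(T_1)+d(T_2)$ and $V(T)\setminus V(T_1)=W$. Let $\mathcal C$ be the set of clusters of $X$ disjoint from $T$, and put $\Pi=\sum_{C\in\mathcal C}\pi'(C)\le\pi(V\setminus V(T))$.

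\emph{A forest for $I$.} Each piece of $T_1$ is special, is longer than $L=\mu/\eps$, or has more than $k$ terminals. Hence $\mu\,m(T_1)\le3\mu m+\eps\,d(T_1)+\mu n/k$. Add to $T_1$ each $C\in\mathcal C$ with $\pi'(C)>0$. This changes the value by $\mu-\pi'(C)$. Therefore
\begin{equation}\label{eq:one}
\OPT_\mu(I)\le(1+\eps)\,d(T_1)+\pi(W)+\big(\pi(V\setminus V(T))-\Pi\big)+\mu(4m+n/k).
\end{equation}

\emph{A tree for $I'$.} Walk along each core and cut it into segments. A segment takes the twigs at all its vertices except the first. End a segment when its twigs hold at least $k$ terminals, when it reaches the first vertex of a later path $Q$, or when the core ends. There are at most $2m+n/k$ segments. Each segment, with its twigs and their at most $2k$ terminals, is a link between its ends.

Replace each segment by a single edge, and keep the edges of the paths $Q$ outside the cores. Every path $Q$ still starts at a vertex connected to $r$ once we add the components of $X$ that meet $T$. These components have $d'$-length zero. The result is connected and contains the representative of each cluster outside $\mathcal C$. Therefore
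\begin{equation}\label{eq:two}
\OPT(I')\le2Lm+d(T_2)-\pi(W)+(L+\mu)(2m+n/k)+\Pi.
\end{equation}

The four terms on the right of \eqref{eq:one} are nonnegative. Divide \eqref{eq:one} by $1+\eps$, add \eqref{eq:two}, and use $\mu\le L/2$ to obtain the lemma.
\end{proof}

The algorithm terminates. Indeed, $\mu_i$ at least doubles in each iteration, distances never increase, and \textsc{Saturate} leaves no cluster once $\mu_i\ge\max_vd(r,v)$. Let $q$ be the last iteration. Write $m_i=m(X_i)$, $n_i=n(I_i)$, and $v_i=\val_{\mu_i}(X_i)$, the value being taken in $I_i$. Set $v_0=\OPT(I)$ and $v_{q+1}=0$.

\begin{lemma}\label{lem:select}
For $1\le i\le q$,
\[
\frac{\mu_in_i}{k}\le\frac{v_{i-1}}J,\qquad
v_i\le(\alpha+\eps)\Big(\OPT_{\mu_i}(I_i)+\frac{v_{i-1}}J\Big),\qquad
\mu_im_i\le\frac4J\,(v_{i-1}+v_i+v_{i+1}).
\]
\end{lemma}

\begin{proof}
We have $\mu_{i-1}n_i\le v_{i-1}$. For $i=1$ this follows from $\Delta\le\OPT(I)$, and for $i>1$ it follows from $n_i\le m_{i-1}$. So every candidate $\nu_j$ of iteration $i$ satisfies $\nu_jn_i/k\le4^Jv_{i-1}/k=v_{i-1}/J$. Let $G_j=\val_{\nu_j}(X^j)$ after saturation. Corollary~\ref{cor:forest} gives
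\begin{equation}\label{eq:cand}
G_j\le(\alpha+\eps)\big(\OPT_{\nu_j}(I_i)+v_{i-1}/J\big).
\end{equation}
This proves the first two inequalities.

The third is trivial for $i=q$, so let $i<q$. Put $G_J=0$. The forest $X^j$ is also tried at the opening cost $\nu_j/2$ when $j>J+1$. Hence $G_{j-1}\le G_j-\nu_j\,m(X^j)/2$ for all $J<j\le2J$. Summing and using the choice of $\mu_i$ gives $J\mu_im_i/2\le G_{2J}$.

Finally, $\nu_{2J}=4^J\mu_{i-1}\le\mu_{i+1}$. Applying Lemma~\ref{lem:lift} to $X_{i+1}$ therefore shows $\OPT_{\nu_{2J}}(I_i)\le v_i+v_{i+1}$. As $\alpha+\eps\le2$, inequality \eqref{eq:cand} gives $G_{2J}\le2(v_{i-1}+v_i+v_{i+1})$.
\end{proof}

\subsection{Finding the Approximation Factor}

Let $S=v_1+\dots+v_q$ and $\OPT=\OPT(I)$. By Lemma~\ref{lem:lift}, the algorithm returns a tree of cost at most $S$. Lemma~\ref{lem:select} and $J=1/\eps^2$ give
\[
\sum_{i=1}^q\mu_i\Big(m_i+\frac{n_i}k\Big)\le13\,\eps^2\,(S+\OPT).
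\]
Now sum Lemma~\ref{lem:progress} over the iterations, with $L=\mu_i/\eps$ in iteration $i$. The terms $\OPT(I_i)$ telescope, so
\[
\sum_{i=1}^q\OPT_{\mu_i}(I_i)\le(1+\eps)\big(\OPT+91\eps\,(S+\OPT)\big).
\]
The second inequality of Lemma~\ref{lem:select} then yields
\[
S\le(\alpha+\eps)\Big((1+\eps)\big(\OPT+91\eps(S+\OPT)\big)+\eps^2(S+\OPT)\Big)\le\alpha\,\OPT+200\,\eps\,(S+\OPT).
\]
Thus $S\le\frac{\alpha+200\eps}{1-200\eps}\,\OPT$, and this factor tends to $\alpha$ as $\eps\to0$.

\begin{lemma}\label{lem:time}
For fixed $\eps$, Algorithm~\ref{alg:main} runs in polynomial time.
\end{lemma}

\begin{proof}
Since $\mu_i$ at least doubles, it reaches $\max_vd(r,v)$ after polynomially many iterations. Each iteration makes $J$ calls to \textsc{Round} and \textsc{Saturate} and enumerates links of constant size. The distances and penalties of every $I_i$ are integer combinations of $\mu_0$ and the input numbers. They are nonnegative and bounded by the original diameter or by $\pi(V)$. So they have polynomial length.
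\end{proof}

Rescaling $\eps$ gives the main result.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, Prize-Collecting Steiner Tree, rooted or unrooted, has a deterministic polynomial-time $(1+1/\ee+\eps)$-approximation algorithm. In particular, it has a $1.368$-approximation algorithm.
\end{theorem}

\section{Necessities in the Algorithm}\label{sec:need}

The analysis needs both pricings. With the first alone, the integral in Lemma~\ref{lem:integral} diverges whenever $\Lambda(T)<c(T)$. With the second alone, it equals $c(T)+\Lambda(T)$, which is close to $2c(T)$ for a large unit-cost star rooted at a leaf.

The opening cost is what makes sets of bounded size sufficient. Suppose that $n$ terminals with large penalties lie at one point at distance $1$ from $r$. The optimum is $1$, but with the original edge costs the LP \eqref{eq:lp} has value at least $n/(2k)$.

Links prevent us from accounting twice for one path. Consider a long path to an important terminal, with many tiny penalties along it whose sum is the length of the path. An early iteration may pay these penalties, and a later one must buy the path. Links return the penalties at that later time.

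We do not claim that $1+1/\ee$ is optimal. The rounding uses only the marginals of the covered set, which is what lets it handle fractional $y_v$. Without penalties, one can use correlations too.

\subsection{A Better Factor for Steiner Tree}

The following argument combines the two pricings with the random witness trees of~\cite{BGRS}.

\begin{theorem}
Steiner Tree has a $1.347$-approximation algorithm with polynomial expected running time.
\end{theorem}

\begin{proof}
Take a terminal as the root and give the others infinite penalty. Section~\ref{sec:iter} applies to such instances: a forest of finite value has no leftover terminal, and residual penalties are again zero or infinite. That section uses $\alpha$ only through Corollary~\ref{cor:forest} and the bound $\alpha+\eps\le2$. So it suffices to round a solution of \eqref{eq:lp} with all $y_v=1$ at expected cost at most $1.3463\,\LP$. By Markov's inequality, an expected $O(1/\eps)$ repetitions then give cost at most $(1.3463+\eps)\LP$.

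Let each set $A$ arrive according to an independent Poisson process of rate $x_A$. Let $Z_t$ consist of $r$ and the vertices of the sets that arrived before time $t$. When $A$ arrives, connect $A\setminus Z_t$ to $Z_t$ at minimum cost. To implement this, draw sets with probability proportional to $x_A$ until all terminals are covered. The expected cost is
\[
\sum_Ax_A\int_0^\infty\Ex[f_{Z_t}(A\setminus Z_t)]\,dt.
\]
Fix $A$, and put $T=T_A$ and $s=\ee^{-t}$. Each terminal is outside $Z_t$ with probability exactly $s$. So the set $B$ of Lemma~\ref{lem:serve} equals $A\setminus Z_t$ almost surely, and the integrand is at most $g_T(s)$.

We claim that the integrand is also at most $\frac{2s}{1+s}c(T)$. By pruning, adding zero-cost edges, and suppressing vertices of degree two, assume that $r$ has one child, that the other leaves are exactly $A$, and that every remaining vertex has two children. Each such vertex marks one of its child edges, uniformly and independently. The \emph{hub} of an edge is the leaf reached from its lower end by following marked edges downward. Each leaf in $A$ is the hub of exactly one unmarked edge. Assign it the tree path to the hub of that edge's sibling, or to $r$ if there is no sibling. These paths lead toward $r$ without cycling, so the paths of the leaves in $A\setminus Z_t$ connect them to $Z_t$.

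An edge $e$ lies on the paths of $1+Q$ leaves, where $Q$ counts the consecutive marked edges going upward from $e$, starting with $e$. Thus $\Pr[Q\ge j]\le2^{-j}$. The events $\{v\in Z_t\}$ are increasing in the independent indicators of arrival before $t$. Harris's inequality~\cite{H} states that increasing events in a product space are positively correlated. So $e$ is used with probability at most
\[
1-\Ex\big[(1-s)^{1+Q}\big]\le1-\sum_{j\ge0}2^{-j-1}(1-s)^{j+1}=\frac{2s}{1+s}.
\]

Write $c=c(T)$, $\Lambda=\Lambda(T)$, and $K=c-\Lambda$. Using each of the three bounds on its own range of $s$, the integral for $A$ is at most
\begin{align*}
&\int_0^{1/5}(c+\Lambda)\,ds+\int_{1/5}^{1/2}\frac{2c}{1+s}\,ds+\int_{1/2}^1\Big(\frac Ks+\Lambda\Big)ds\\
&\qquad=\Big(\frac9{10}+2\ln\frac54\Big)\Lambda+\Big(\frac15+\ln2+2\ln\frac54\Big)K\ \le\ 1.3463\,c.\qedhere
\end{align*}
\end{proof}

\end{document}
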